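\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\PP}{\mathcal{P}^1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}

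\title[The Subgroup Isomorphism Problem in rank three]{On the Subgroup Isomorphism Problem for elementary abelian groups of rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Subgroup Isomorphism Problem asks which finite groups can occur among the normalized units of an integral group ring $\Z G$ only if they occur in the finite group $G$. We show that $C_p\times C_p\times C_p$ is such a group for every prime $p$. To do so we study lattices by means of group cohomology and combine this with the first Steenrod operation. This continues work of W.~Kimmerle and M.~Hertweck on rank two.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $\V(\Z G)$ be the group of units of augmentation one in its integral group ring. A finite subgroup of $\V(\Z G)$ resembles a subgroup of $G$ in many ways. For instance its order divides $|G|$ and its exponent divides the exponent of $G$, see \cite{Sehgal}. The counterexamples to the Isomorphism Problem \cite{HertweckIso} and to the Zassenhaus Conjecture \cite{EM18} show that this resemblance has limits. To locate them Kimmerle proposed to fix the subgroup and to let $G$ vary, cf.\ \cite{MargolisSIP}.

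\medskip
\textbf{Subgroup Isomorphism Problem:} For which finite groups $U$ is it true that, for every finite group $G$, an embedding of $U$ in $\V(\Z G)$ exists only if $U$ embeds in $G$?
\medskip

The answer is positive for cyclic groups of prime power order by a theorem of Cohn and Livingstone \cite{CL}. In 2007 Kimmerle proved it for $C_2\times C_2$ \cite{Kimmerle} and Hertweck for $C_p\times C_p$ with $p$ odd \cite{HertweckCpCp}, and Margolis later added $C_4\times C_2$ \cite{MargolisSIP}. Further results put restrictions on $G$. A recent one, due to Pacifici, del R\'io and Vergani, concerns certain Frobenius groups $U$ and solvable $G$ \cite{PRV}.

The \emph{$p$-rank} of a group is the largest rank of an elementary abelian $p$-subgroup. The theorems of Kimmerle and Hertweck are the first step in comparing the $p$-ranks of $G$ and $\V(\Z G)$. To our knowledge the next step has not been taken for any prime. Already for $G=\PSL_3(3)$, which has $3$-rank two, Kimmerle and Margolis found an elementary abelian group of order $27$ in $\V(\mathbb{Q}G)$ whose non-trivial elements have integral partial augmentations supported on the elements of order $3$ \cite[Proposition 4.3]{KM}. We settle the case of rank three for all primes and all finite groups.

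\begin{theorem}\label{ThMain}
Let $G$ be a finite group and $p$ a prime. If $\V(\Z G)$ contains a subgroup isomorphic to $C_p\times C_p\times C_p$, then so does $G$.
\end{theorem}

For $p\geq5$ the proof does not use the classification of the finite simple groups. We do not decide the problem for rank four or more.

Our main tool is a statement on cohomology. A finite subgroup $U$ of $\V(\Z G)$ gives a homomorphism of augmented rings $\rho\colon\Z U\to\Z G$. Restriction of scalars along $\rho$ is exact and preserves trivial modules, so it induces a homomorphism of graded rings
\[\rho^*\colon H^*(G,\F_p)\longrightarrow H^*(U,\F_p),\]
and likewise for integral coefficients. Steenrod operations depend on the comultiplication of the group ring, which $\rho$ need not respect. Nevertheless the first of them, $\PP$, is preserved on many classes. By a \emph{transferred Chern class} we mean a class $\tr_H^G(\theta)$, where $H\leq G$ and $\theta\in H^*(H,\F_p)$ is a homogeneous polynomial in Chern classes of complex representations of $H$.

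\begin{theorem}\label{ThSteenrod}
Let $G$ be a finite group, $U$ a finite subgroup of $\V(\Z G)$ and $p$ an odd prime. Then
\[\PP(\rho^*\eta)=\rho^*(\PP\eta)\]
for every transferred Chern class $\eta\in H^*(G,\F_p)$.
\end{theorem}

To apply this we need to know $\rho^*$ on the subgroups of order $p$, and here we start from the lattice method of B\"achle and Margolis \cite{BM}. Margolis' idea in his work on the Conway groups \cite{MargolisConway} is that the eigenvalues of a unit force lattices to have non-free summands of rank $1$ or $p-1$, and that this information can be passed along a Brauer tree and compared with what is known at a leaf. It was developed for all blocks of defect one in \cite{CM, EM22}. Our blocks have no Brauer tree, and Proposition~\ref{PropLattice} is proved with group cohomology. There is a resemblance, in that walking around the tree of a principal block amounts to following a projective resolution of the trivial lattice \cite{Green}, and such a resolution exists for every group.

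Section 2 contains this proposition and its consequences for normal subgroups. In Section 3 we prepare one lemma on free loop spaces and one on polynomials. Both theorems are proved in Section 4.

\section{Preliminaries and methods}

For $u=\sum_h u_hh\in\Z G$ and $g\in G$ let $\varepsilon_g(u)$ be the \emph{partial augmentation}, i.e.\ the sum of the $u_h$ over the conjugates $h$ of $g$. Let $u\neq 1$ be a torsion unit in $\V(\Z G)$. Then $\varepsilon_1(u)=0$ by the Berman--Higman Theorem \cite[Proposition 1.4]{Sehgal}, and $\varepsilon_g(u)=0$ unless the order of $g$ divides that of $u$ \cite[Theorem 2.3]{HertweckBrauer}. If $u$ has prime order and $\varepsilon_g(u)$ is its only non-zero partial augmentation, then $u$ is \emph{rationally conjugate} to $g$, i.e.\ conjugate to $g$ in $\mathbb{Q}G$ \cite[Theorem 2.5]{MRSW}. For $N\trianglelefteq G$ we write $\V(\Z G,N)$ for the kernel of $\V(\Z G)\to\V(\Z[G/N])$.

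\subsection{Cohomology classes as functions}

Cohomology has coefficients in $\F_p$ unless we say otherwise. The general facts we use can be found in \cite{Benson}. Among them are Quillen's theorems that the Krull dimension of $H^*(G)$ is the $p$-rank of $G$, and that a class vanishing on all elementary abelian $p$-subgroups is nilpotent.

If $E$ is elementary abelian of rank $r$, then $H^*(E)$ modulo its nilpotent elements is the symmetric algebra $S(E)=\F_p[y_1,\dots,y_r]$ on the dual of $E$. The $y_i$ have cohomological degree $2$ for odd $p$ and $1$ for $p=2$. So a class in $H^*(E)$ defines a polynomial function on $E$ and on $\overline{\F}_p\otimes E$. For odd $p$ the operation $\PP$ acts on $S(E)$ as the derivation with $\PP y_i=y_i^p$.

Let $\eta\in H^*(G)$ and $g\in G$ with $g^p=1$. We pull $\eta$ back along the homomorphism $\Z/p\to G$, $1\mapsto g$, and denote the value at $1$ by $\eta(g)\in\F_p$. Integral classes are evaluated by reducing them modulo $p$. The transfer to an elementary abelian group from a proper subgroup is zero. Hence for $g$ of order $p$, $H\leq G$ and $\theta\in H^*(H)$ the double coset formula gives
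\begin{equation}\label{EqTransfer}
\tr_H^G(\theta)(g)=\sum_{hH,\ ghH=hH}\theta(h^{-1}gh).
\end{equation}
The number of terms is congruent to $[G:H]$ modulo $p$.

\subsection{The lattice method}

Let $y$ generate a finite cyclic group, with $p$-part $y_p$ and $p'$-part $y_{p'}$, and let $L$ be a $\Z_p\langle y\rangle$-lattice. Over a suitable unramified extension of $\Z_p$ the lattice $L$ is the direct sum of the eigenspaces $L_\xi$ of $y_{p'}$. If $y_p$ has order $p$, then $L_\xi$ is, as a $\langle y_p\rangle$-lattice, a sum of $a_\xi$ trivial lattices, $b_\xi$ indecomposable lattices of rank $p-1$ and a free lattice, cf.\ \cite[Propositions 2.3, 2.4]{BM}. The trace of $y$ on $L$ is then $\sum_\xi\xi(a_\xi-b_\xi)$. Free summands contribute nothing to the trace, and this remains true if $y_p$ has larger order. Thus:
\begin{equation}\label{EqLattice}
\text{if $y_p\neq1$ and $y$ has non-zero trace on $L$, then $L$ is not projective over $\langle y_p\rangle$.}
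\end{equation}

We apply this to the indecomposable summands of the group ring itself. The way we use their local endomorphism rings goes back to Carlson's theorem that the variety of an indecomposable module is connected \cite{Carlson}. For groups with a Sylow $p$-subgroup of order $p$ the first assertion below is \cite[Theorem 1.1]{EM22}.

\begin{proposition}\label{PropLattice}
Let $U$ be a finite subgroup of $\V(\Z G)$ and let $u\in U$ have order $p$. Then $u$ is rationally conjugate to some $g\in G$, and $(\rho^*\eta)(u)=\eta(g)$ for all $\eta\in H^*(G)$.
\end{proposition}

\begin{proof}
We may assume $U=\langle u\rangle$. Let $\Gamma=U\times G$ act on $M=\Z_pG$ by $(v,h)m=vmh^{-1}$. The trace of $(u,h)$ on $M$ is $|C_G(h)|\varepsilon_h(u)$. Fix a decomposition of $M$ into indecomposable $\Z_p\Gamma$-lattices. They are all projective over $G$. For each summand $L$ write the trace of $(u,h)$ on $L$ as $|C_G(h)|\varepsilon_h(L)$. Then $\varepsilon_h(u)=\sum_L\varepsilon_h(L)$. Moreover the sum of the $\varepsilon_h(L)$ over the conjugacy classes of $G$ is the trace of $u$ on the lattice of coinvariants $L_G$.

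Call $g\in G$ \emph{relevant} for $L$ if $g^p=1$ and $L$ is not projective over $\Delta_g=\langle(u,g)\rangle$. If $\varepsilon_h(L)\neq0$, then $h_p$ is relevant for $L$. Indeed, by \eqref{EqLattice} the lattice $L$ is not projective over $\langle(u,h_p)\rangle$. So it is not projective over the subgroup of order $p$ of this cyclic group. That subgroup therefore does not lie in $G$, which means $h_p^p=1$.

We claim that all elements relevant for $L$ are conjugate. We may assume that $L$ is not projective, so that its stable endomorphism ring $R=\widehat{\Ext}{}^0_\Gamma(L,L)$ is local. Let $x\in H^2(U,\Z)$ be the generator with $x(u)=1$. It is represented by an exact sequence
\[0\to\Z\to\Z U\to\Z U\to\Z\to0.\]
After tensoring with $L$ the middle terms become projective, as $L$ is projective over $G$. So $x$ acts invertibly on $\widehat{\Ext}{}^*_\Gamma(L,L)$, and each $\theta\in H^{2d}(G,\Z)$ with $d>0$ defines an element $a_\theta=x^{-d}\theta$ of $R$. Let $g$ be relevant for $L$. On $\Delta_g$ we have $\theta=\theta(g)x^d$. So $a_\theta-\theta(g)$ restricts to zero in the non-zero ring $\widehat{\Ext}{}^0_{\Delta_g}(L,L)$, and hence
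\begin{equation}\label{EqResidue}
a_\theta\equiv\theta(g)\quad\text{modulo the maximal ideal of $R$.}
\end{equation}
If $g'$ is relevant too, we get $\theta(g)=\theta(g')$ for all $\theta$. Apply this to the Chern classes of a complex representation of $G$. If $g$ has the eigenvalue $e^{2\pi ij/p}$ with multiplicity $m_j$, their values at $g$ are the coefficients of $\prod_j(1+jt)^{m_j}\in\F_p[t]$. This polynomial and the degree of the representation determine the $m_j$. So all characters agree on $g$ and $g'$, and the claim follows.

Since $M_G=\Z_p$ is the trivial lattice, there is one summand $L_0$ with $(L_0)_G=\Z_p$, and $L_G=0$ for all the others. For $g\in G$ consider the sum of the $\varepsilon_h(L)$ over those classes for which $h_p$ is conjugate to $g$. By the claim it is zero for all $g$ if $L\neq L_0$. For $L=L_0$ it is $1$ if $g$ is relevant for $L_0$ and zero otherwise, and a relevant element $g$ exists. As $\varepsilon_h(u)=0$ unless $h$ has order $p$, adding over all $L$ shows that $\varepsilon_g(u)=1$ and that the other partial augmentations vanish. So $u$ is rationally conjugate to $g$.

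On lattices which are projective over $G$ the functor $(-)_G$ is exact and preserves projective lattices. It therefore induces a ring homomorphism $\widehat{\Ext}{}^*_\Gamma(L_0,L_0)\to\widehat H^*(U,\Z_p)$. This sends $x$ to $x$. It sends $\theta$ to $\rho^*\theta$, because $(M\otimes Y)_G$ is the restriction of $Y$ along $\rho$ for every $\Z_pG$-lattice $Y$. In degree zero it is a surjection from a local ring to $\F_p$, so \eqref{EqResidue} gives $(\rho^*\theta)(u)=\theta(g)$. Finally let $\eta\in H^*(G)$ be homogeneous of positive degree. By the Bockstein spectral sequence $\eta^{p^a}$ is, for large $a$, the reduction of an integral class of even degree. Since $\eta$ and $\eta^{p^a}$ have the same values, and so do their images under $\rho^*$, the proof is complete.
\end{proof}

In the situation of the proposition $u\in\V(\Z G,N)$ holds if and only if $g\in N$. We use this without further mention.

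We will also use the following positivity, as is done in \cite{HertweckCpCp, KM}. Let $E\leq\V(\Z G)$ be an elementary abelian $p$-group, let $e\in E$ be rationally conjugate to $g_e\in G$, and let $\chi$ be an ordinary character of $G$ or a Brauer character for a prime other than $p$. By \cite[Theorem 3.2]{HertweckBrauer} the function $e\mapsto\chi(g_e)$ is a character of $E$. Hence
\begin{equation}\label{EqPositive}
\sum_{e\in E}\chi(g_e)\overline{\psi(e)}\geq0\quad\text{for every linear character $\psi$ of $E$.}
\end{equation}

\subsection{Normal subgroups}

In this subsection $E$ is an elementary abelian $p$-subgroup of $\V(\Z G)$ and $N$ is a normal subgroup of $G$.

\begin{definition}
We call $E$ \emph{detected} in $G$ if the polynomials $\rho^*\eta$, for $\eta\in H^*(G)$ homogeneous of positive degree, have no common zero in $\overline{\F}_p\otimes E$ except $0$.
\end{definition}

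This holds if and only if $S(E)$ is a finite module over the image of $H^*(G)$. So the rank of a detected group is at most the $p$-rank of $G$. Groups of order $p$ are detected by Proposition~\ref{PropLattice}, since for $g$ of order $p$ some Chern class of a faithful representation is non-zero at $g$.

\begin{lemma}\label{LemDetected}
\begin{enumerate}
\item[(a)] If $E_1=E\cap\V(\Z G,N)$ is detected in $G$ and $E/E_1$ is detected in $G/N$, then $E$ is detected in $G$.
\item[(b)] If $N$ is a $p$-group and $E\leq\V(\Z G,N)$, then $E$ is detected and embeds in $N$.
\item[(c)] If $G$ has $p$-rank two and $N\cong C_p\times C_p$, then $E$ is detected.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The maps $\rho^*$ commute with inflation and restriction. The classes inflated from $G/N$ force a common zero to lie in $\overline{\F}_p\otimes E_1$, so it is $0$.

(b) We use Weiss' theorem \cite[Theorem 2]{Weiss}: a $\Z_p$-lattice for a finite $p$-group is a permutation lattice if it is free over a normal subgroup whose fixed points form a permutation lattice. It applies to the $(E\times N)$-lattice $\Z_pG$, since $E$ acts trivially on the fixed points of $N$. On a permutation basis $N$ acts freely and $E$ stabilizes each $N$-orbit. So a point stabilizer is the graph of a homomorphism $E\to N$. An element $e\neq1$ of $E$ has trace $|G|\varepsilon_1(e)=0$ and thus fixes no basis element. Hence this homomorphism is injective and $\Z_pG$ is free over $E$. The Eckmann--Shapiro Lemma now gives $H^*(E)\cong H^*(G,\operatorname{Hom}_E(\F_pG,\F_p))$, which is a finite $H^*(G)$-module.

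(c) Set $C=C_G(N)$ and $E_1=E\cap\V(\Z G,C)$. As $G/C$ embeds in $\operatorname{GL}_2(p)$, the group $E/E_1$ has order at most $p$. All elements of order $p$ in $C$ lie in $N$, so $E_1\leq\V(\Z G,N)$. Now use (a) and (b).
\end{proof}

\begin{lemma}\label{LemRelative}
Assume $E\leq\V(\Z G,N)$. There is a homomorphism of graded rings $\rho_N^*\colon H^*(N)^G\to H^*(E)$ which commutes with the Bockstein and has the following properties for homogeneous $\eta$.
\begin{enumerate}
\item[(a)] Some power of $\rho_N^*\eta$ lies in the image of $\rho^*$.
\item[(b)] If $e\in E$ is rationally conjugate to $g\in N$, then $(\rho_N^*\eta)(e)=\eta(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Induction from $N$ to $G$ followed by restriction along $\rho$ is exact. It takes $\F_p$ to $X=\F_p[G/N]$, on which $E$ acts trivially. So it gives a ring homomorphism
\[H^*(N)\longrightarrow\Ext^*_{\F_pE}(X,X)=H^*(E)\otimes\operatorname{End}_{\F_p}(X).\]
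This is already defined on integral cochains, so it commutes with the Bockstein. Right multiplication by $h\in G$ identifies the induction functor with its twist by $h$. Hence the image of a $G$-invariant class commutes with the right action of $G/N$ on $X$, i.e.\ it lies in $H^*(E)\otimes\F_p[G/N]$. We define $\rho_N^*$ by applying the augmentation to the second factor.

As the augmentation $X\to\F_p$ is a map of $G$-modules, $\rho_N^*(\theta|_N)=\rho^*\theta$ for all $\theta\in H^*(G)$. To prove (a) and (b) we may assume that $\eta$ has positive degree, and even degree if $p$ is odd. The Evens norm of $1+\eta$ restricts to $(1+\eta)^{[G:N]}$ on $N$. So $\eta^{p^a}$ is a restriction from $G$, where $p^a$ is the $p$-part of $[G:N]$. This gives (a), and (b) follows from Proposition~\ref{PropLattice}.
\end{proof}

\section{Loops and polynomials}

The first lemma of this section goes into the proof of Theorem~\ref{ThSteenrod}. The second is the reason why that theorem bounds the rank.

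Let $\T$ be the circle group. If $\T$ acts on a space or a spectrum $X$, multiplication with the fundamental class of $\T$ is an operator $\sigma\colon H_n(X)\to H_{n+1}(X)$. We write $\sigma^*$ for the dual operator on cohomology. It is natural for equivariant maps and zero for trivial actions. For diagonal actions it is a graded derivation with respect to the cross product. Let $LBG$ be the free loop space of $BG$, with $\T$ acting by rotation, and let $\ev\colon LBG\to BG$ be evaluation at the base point.

\begin{lemma}\label{LemLoops}
If $\eta\in H^*(G)$ is a transferred Chern class, then $\sigma^*\ev^*\eta=0$.
\end{lemma}

\begin{proof}
The components of $LBG$ are the spaces $BC$ with $C=C_G(g)$, for $g$ running through representatives of the conjugacy classes. Rotation followed by evaluation is the map $\T\times BC\to BG$ induced by
\[\mu\colon\Z\times C\to G,\qquad(n,c)\mapsto g^nc.\]
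So it suffices to show that $\mu^*\eta$ is inflated from $C$.

Let $\eta=\tr_H^G(\theta)$. By the double coset formula $\mu^*\eta$ is a sum of classes $\tr_\Lambda^{\Z\times C}(\theta_\Lambda)$. Here $\Lambda$ is the stabilizer of a point of $G/H$, and $\theta_\Lambda$ is a polynomial in Chern classes of representations of $\Lambda$ with finite image. Let $\overline\Lambda$ be the image of $\Lambda$ in $C$. The kernel of $\Lambda\to\overline\Lambda$ is a central subgroup $m\Z$ with $m>0$. Each of our representations is a sum of representations on which $m\Z$ acts by scalars. Such a summand becomes trivial on $m\Z$ after tensoring with a suitable linear character which factors through the projection $\Lambda\to\Z$. This does not change its Chern classes, since $H^2(\Z,\Z)=0$. So $\theta_\Lambda$ is inflated from a class $\overline\theta\in H^*(\overline\Lambda)$. Transferring first to $\Z\times\overline\Lambda$ we see that $\tr_\Lambda^{\Z\times C}(\theta_\Lambda)$ is $[\Z\times\overline\Lambda:\Lambda]$ times the inflation of $\tr_{\overline\Lambda}^C(\overline\theta)$.
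\end{proof}

Part (a) of the next lemma is the argument of Chevalley and Warning.

\begin{lemma}\label{LemPolynomial}
Let $f\in\F_p[y_1,\dots,y_r]$ satisfy $f(0)=0$ and $f(v)=1$ for all $0\neq v\in\F_p^r$.
\begin{enumerate}
\item[(a)] The degree of $f$ is at least $r(p-1)$.
\item[(b)] If $p$ is odd, $r=3$ and $f$ is homogeneous of degree $p(p-1)$, then $\PP\PP f\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S^+$ be spanned by the monomials in which all $r$ exponents are positive multiples of $p-1$, and $S^-$ by the other monomials. Write $f=f^++f^-$ accordingly. The values of an element of $S^-$ on $\F_p^r$ add up to $0$, while those of $f$ add up to $-1$. So $f^+\neq0$, which proves (a).

Both $S^+$ and $S^-$ are stable under $\PP$. We have $S^+=I\otimes I\otimes I$, where $I$ has the basis $b_j=y^{j(p-1)}$ for $j\geq1$, and $\PP b_j=-jb_{j+1}$. Thus $I$ is a direct sum of Jordan blocks of size $p$. In other words it is free over the Hopf algebra $\F_p[\PP]/((\PP)^p)$, and therefore so is $S^+$. If $\PP\PP f=0$, it follows that $f^+=(\PP)^{p-2}f_0$ for some $f_0\in S^+$ of degree $2(p-1)$. But $S^+$ is zero in degrees below $3(p-1)$, which contradicts $f^+\neq0$.
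\end{proof}

\section{Proofs of main results}

We begin with Theorem~\ref{ThSteenrod}. We use topological Hochschild homology with its natural $\T$-action, for which we refer to \cite{AR}. Two facts are needed.

First, for a ring spectrum $R$ the cyclic bar construction of $R\wedge G_+$ is the smash product of those of $R$ and $G_+$. Hence $\THH(R\wedge G_+)\simeq\THH(R)\wedge LBG_+$ with the diagonal $\T$-action. Second, for odd $p$ we have B\"okstedt's calculation \cite{Bokstedt}, see \cite[Theorem 5.12]{AR}:
\[H_*(\THH(\Z))=H_*(H\Z)\otimes\textstyle\bigwedge(\sigma\bar\xi_1)\otimes\F_p[\sigma\bar\tau_1].\]
Here $\bar\xi_1$ and $\bar\tau_1$ are the classes of lowest positive degree in $H_*(H\Z)$, their degrees being $2p-2$ and $2p-1$. In particular $H_{2p-2}(\THH(\Z))$ is spanned by $\bar\xi_1$, and $\sigma$ is injective on it.

\medskip
\textit{Proof of Theorem~\ref{ThSteenrod}:} Let $\mathbb S$ be the sphere spectrum. The homomorphism $\rho$ gives a map of ring spectra $\mathbb S\wedge U_+\to H\Z\wedge G_+$. Applying $\THH$ and restricting to constant loops we obtain the Dennis trace map
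\[\tau\colon\Sigma^\infty BU_+\longrightarrow\Sigma^\infty LBU_+\longrightarrow\THH(\Z)\wedge LBG_+.\]
It is $\T$-equivariant for the trivial action on the source. Therefore $\tau^*\sigma^*=0$.

Let $\iota\in H^0(\THH(\Z))$ be the class of $\THH(\Z)\to H\Z\to H\F_p$. For all $\theta\in H^*(G)$ we have
\begin{equation}\label{EqDennis}
\tau^*(\iota\times\ev^*\theta)=\rho^*\theta.
\end{equation}
Indeed, composing $\tau$ with $\THH(\Z)\to H\Z$ amounts to passing to the ordinary Hochschild complex of $\Z G$. There a bar chain $[u_1|\dots|u_n]$ of $U$ is sent to $(u_1\cdots u_n)^{-1}\otimes u_1\otimes\dots\otimes u_n$. The map $\ev$ applies the augmentation to the first tensor factor. What remains is the map of bar complexes induced by $\rho$, and this proves \eqref{EqDennis}.

By B\"okstedt's calculation $\sigma^*$ maps $H^{2p-1}(\THH(\Z))$ onto $H^{2p-2}(\THH(\Z))$. Choose $\lambda$ with $\sigma^*\lambda=\PP\iota$. For a transferred Chern class $\eta$ Lemma~\ref{LemLoops} gives
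\[\PP\iota\times\ev^*\eta=\sigma^*(\lambda\times\ev^*\eta),\]
so this class is annihilated by $\tau^*$. Now \eqref{EqDennis} and the Cartan formula yield
\[\PP(\rho^*\eta)=\tau^*(\PP\iota\times\ev^*\eta)+\tau^*(\iota\times\ev^*\PP\eta)=\rho^*(\PP\eta),\]
as claimed. \hfill\qed

\medskip
For the proof of Theorem~\ref{ThMain} we need Blackburn's list of the $p$-groups of rank at most two for odd $p$ \cite{Blackburn}, see \cite[Theorem A.1]{DRV}. It shows that such a group is metacyclic, or is non-abelian with cyclic centre and an abelian subgroup of index $p$, or is a $3$-group of maximal class. For $p\leq3$ we also use the $p$-ranks and automorphisms of the quasisimple groups, as recorded in \cite[Chapters 2--5]{GLS}. We write $\PSL_n^\epsilon$ for $\PSL_n$ if $\epsilon=1$ and for $\PSU_n$ if $\epsilon=-1$.

\medskip
\textit{Proof of Theorem~\ref{ThMain}:} Suppose that $G$ has $p$-rank at most two and that $E\leq\V(\Z G)$ is elementary abelian of order $p^3$. Then $E$ is not detected, so by Lemma~\ref{LemDetected}(c) no normal subgroup of $G$ is isomorphic to $C_p\times C_p$. By Proposition~\ref{PropLattice} the group $E$ meets $\V(\Z G,O_{p'}(G))$ trivially, so we may assume from the start that $O_{p'}(G)=1$. Let $P$ be a Sylow $p$-subgroup of $G$. We reach a contradiction in each of four cases.

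\medskip
\textbf{Case 1: $p$ is odd and $P$ is metacyclic.} The elements of order dividing $p$ in $P$ form a subgroup $\Omega$ of order at most $p^2$. Let $N=O^p(G)$ and $Q=P\cap N$. A group with a non-abelian metacyclic Sylow $p$-subgroup has a non-trivial $p$-quotient \cite[IV.8.6]{Huppert}, so $Q$ is abelian.

Assume first that $Q=P$. Let $x_1,x_2$ be the first Chern classes of two linear characters of $P$ whose kernels meet trivially. The class $1-(1-x_1^{p-1})(1-x_2^{p-1})$ has value $1$ at all elements of order $p$. By \eqref{EqTransfer} the same holds for its transfer to $G$ divided by $[G:P]$. By Proposition~\ref{PropLattice} the image under $\rho^*$ is a polynomial as in Lemma~\ref{LemPolynomial} with $r=3$. Its degree is at most $2(p-1)$, a contradiction.

So $Q\neq P$. Write $N_N(Q)=Q\rtimes K$. As $Q$ is abelian and $N$ has no non-trivial $p$-quotient, $C_Q(K)=1$. By the Frattini argument the normalizer of $K$ in $N_G(Q)$ is then a complement to $Q$. Hence $P$ splits over $Q$, so $\Omega\not\leq Q$ and $Q$ is cyclic. Every element of order $p$ in $G$ maps into the normal subgroup $\Omega N/N$ of $G/N$. Set $E_1=E\cap\V(\Z G,N)$. By Lemma~\ref{LemDetected}(b) the group $E/E_1$ embeds in $\Omega N/N$, so $|E_1|\geq p\,|\Omega\cap Q|$. In particular $E_1\neq1$, so $N$ contains elements of order $p$. Thus $Q\neq1$ and $|E_1|\geq p^2$.

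Let $x$ be the first Chern class of a faithful linear character of $Q$. The class $\eta=[N:Q]^{-1}\tr_Q^N(x^{p-1})$ has value $1$ at all elements of order $p$ in $N$. This determines $\eta$, because $H^{2p-2}(N)$ embeds in $H^{2p-2}(Q)\cong\F_p$. So $\eta$ is $G$-invariant. By Lemma~\ref{LemRelative} the polynomial $\rho_N^*\eta$ of degree $p-1$ has value $1$ at all non-trivial elements of $E_1$. This contradicts Lemma~\ref{LemPolynomial}(a).

\medskip
\textbf{Case 2: $p$ is odd and $P$ is non-abelian with cyclic centre and an abelian subgroup $A$ of index $p$.} Let $Z$ be the central subgroup of order $p$. The group $P$ has a faithful irreducible representation $W$, and $W$ is induced from a linear character of $A$.

Every maximal elementary abelian subgroup $F$ of $P$ has rank two and contains $Z$. The character of $W$ vanishes at each $a\in F\setminus Z$. This is clear if $a\notin A$. If $a\in A$, then $F=\Omega_1(A)$ is normal and not central in $P$. So $a$ is conjugate to $az$ for some $1\neq z\in Z$, and $z$ acts on $W$ as a non-trivial scalar. Hence $W|_F$ is the sum of the $p$ extensions of a faithful character of $Z$. For a suitable basis $x,y$ of the first Chern classes of $F$ its total Chern class is
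\[\prod_{j\in\F_p}(1+x+jy)=1-y^{p-1}+(x^p-xy^{p-1}).\]
So $\theta=c_p(W)^{p-1}-c_{p-1}(W)^p$ restricts on $F$ to the Dickson invariant
\[D=(x^p-xy^{p-1})^{p-1}+y^{p(p-1)}=\sum_{i=0}^px^{(p-i)(p-1)}y^{i(p-1)}=\frac{x^{p^2}y-xy^{p^2}}{x^py-xy^p}.\]
The sum shows that $D$ has value $1$ at all non-trivial elements of $F$, and the quotient shows that $D$ does not depend on the basis. Put $d=x^py-xy^p$. Then $\PP d=0$ and $\PP(x^{p^2}y-xy^{p^2})=d^p$. Hence $\PP D=d^{p-1}$ and $\PP\PP D=0$.

Let $\eta=[G:P]^{-1}\tr_P^G(\theta)$. By the double coset formula, used as for \eqref{EqTransfer}, the class $\eta$ restricts to $D$ on every maximal elementary abelian $p$-subgroup of $G$. So $\PP\PP\eta$ is nilpotent by Quillen's theorem. Both $\eta$ and $\PP\eta$ are transferred Chern classes, since $\PP$ commutes with transfer and preserves the ring generated by the Chern classes of $W$. Let $f$ be the image of $\rho^*\eta$ in $S(E)$. Applying Theorem~\ref{ThSteenrod} twice gives $\PP\PP f=0$. On the other hand $f$ is homogeneous of degree $p(p-1)$ and by Proposition~\ref{PropLattice} it has value $1$ at all non-trivial elements of $E$. This contradicts Lemma~\ref{LemPolynomial}(b).

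\medskip
\textbf{Case 3: $p=3$ and $P$ is not as in Case 1 or 2.} Then $P$ has maximal class and order at least $3^5$. By \cite[Lemmas 2.1--2.3]{PS} its centre $Z$ has order $3$, and $P$ has a $2$-generated subgroup $C$ of index $3$ such that $C'=Z$, the group $F=\Omega_1(C)$ has order $9$ and $C=C_P(F)$. So $C$ is minimal non-abelian and $F$ is central in $C$. R\'edei's classification of the minimal non-abelian $p$-groups gives
\[C=\langle a,b\mid a^{3^m}=b^{3^n}=1,\ a^b=a^{1+3^{m-1}}\rangle\quad\text{with } m,n\geq2.\]
Replacing the first relation by $a^{3^{m+1}}=1$ defines a central extension of $C$ by a group of order $3$, because $1+3^{m-1}$ has order $9$ modulo $3^{m+1}$. The generators of $Z$ lift to elements of order $9$. So the class $x\in H^2(C)$ of this extension is a linear function on $F$ which is non-zero on $Z$.

Let $t\in H^2(P)$ be inflated from a generator of $H^2(P/C)$ and set $\theta=t^2-\tr_C^P(x^2)$. We evaluate $\theta$ at elements $g$ of order $3$ using \eqref{EqTransfer}. If $g\notin C$, then $\theta(g)=t(g)^2=1$. If $g\in F\setminus Z$, its conjugates form the coset $gZ$ and $\theta(g)=-(0+1+1)=1$. If $g\in Z$, then $\theta(g)=0$.

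Now let $\eta=[G:P]^{-1}\tr_P^G(\theta)$. It has value $1$ at the elements of order $3$ which are not conjugate into $Z$. For $1\neq z\in Z$ the group $P$ permutes the cosets $hP$ with $h^{-1}zh\in P\setminus Z$, and it fixes none of them, since a fixed coset lies in $N_G(P)$. Hence $\eta(z)=0$. By Proposition~\ref{PropLattice} the quadratic form $\rho^*\eta$ on $E$ takes only the values $0$ and $1$. Diagonalizing it we see that it is the square of a linear form $\ell$, possibly zero. We conclude:
\begin{equation}\label{EqHyperplane}
\text{$e\in E$ is rationally conjugate to an element of $Z$ if and only if $\ell(e)=0$.}
\end{equation}

If $O_3(G)\neq1$, then $\Omega_1(Z(O_3(G)))$ has order $3$ and so equals $Z$. Then $\ker\ell\leq\V(\Z G,Z)$, which contradicts Lemma~\ref{LemDetected}(b). So the socle of $G$ is a product of non-abelian simple groups of order divisible by $3$. There are at most two factors, so each is normalized by $P$ and hence contains $Z$. Thus $G$ is almost simple. We next determine its socle $L$, which has $3$-rank at most two.

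The alternating groups, sporadic groups and groups of Lie type in characteristic $3$ with this property have $|\Aut(L)|_3\leq27$. So $L$ is of Lie type in another characteristic. If its Sylow $3$-subgroups were cyclic, so would be those of $\Out(L)$, and $P$ would be metacyclic. This leaves $\PSL_3^\epsilon(q)$ with $3\mid q-\epsilon$, the groups $\PSL_4^\epsilon(q)$ and $\PSL_5^\epsilon(q)$ with $3\mid q+\epsilon$, and $\operatorname{PSp}_4(q)'$, $G_2(q)'$, ${}^3D_4(q)$, ${}^2F_4(q)'$. Let $L_0$ be the group of inner-diagonal automorphisms of $L$. In each case a Sylow $3$-subgroup of $L_0$ has a subgroup of index at most $3$ inside a maximal torus. So $P\not\leq L_0$. It follows that $L$ has a field automorphism $\phi$ of order $3$, or for ${}^3D_4(q)$ a graph automorphism $\phi$ of order $3$ with centralizer $G_2(q)$. The group $C_L(\phi)$ has $3$-rank two, so $G$ contains no conjugate of $\phi$. If $[L_0:L]$ were prime to $3$, then $\Out(L)$ would have cyclic Sylow $3$-subgroups and $G$ would contain such a conjugate. Hence $L=\PSL_3^\epsilon(q)$ and $q$ is a cube, so $9\mid q-\epsilon$. Moreover $L_0\not\leq G$, as otherwise $\phi\in G$. The elements of order $3$ outside $L_0$ are conjugate to $\phi^{\pm1}$ \cite[Proposition 4.9.1]{GLS}. So all elements of order $3$ in $G$ lie in $L$.

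An element of order $3$ in $L$ lifts to a matrix in $\SL_3^\epsilon(q)$ with eigenvalues $1,\omega,\omega^2$ (type A) or $\zeta,\zeta,\zeta^{-2}$ (type B), where $\omega$ and $\zeta$ have order $3$ and $9$. The elements of type A form one conjugacy class. The centralizer in $L$ of an element of type B has index $q^2(q^2+\epsilon q+1)$, which is divisible by $3$. So exactly the elements of type A are conjugate into $Z$, and conjugation in $G$ preserves the type.

Let $\varphi$ be the Brauer character of the natural module of $\SL_3^\epsilon(q)$. Then $\alpha=\varphi\overline\varphi-1$ and $\beta=\varphi^3+\overline\varphi^3$ are Brauer characters of $L$ in the defining characteristic. Since $(2\zeta+\zeta^{-2})^3=3(1-\zeta^6)$ has real part $9/2$, they have the following values.
\[\begin{array}{c|ccc}
 &1&\text{type A}&\text{type B}\\ \hline
\alpha&8&-1&2\\
\beta&54&0&9
\end{array}\]
Inducing to $G$ multiplies these values by $[G:L]$. We now combine \eqref{EqPositive} and \eqref{EqHyperplane}. If $\ell=0$, then $\alpha$ and $\psi=1$ give $8-26\geq0$. If $\ell\neq0$, then $\beta$ and a non-trivial character $\psi$ of $E/\ker\ell$ give $54-81\geq0$. Both inequalities are false.

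\medskip
\textbf{Case 4: $p=2$.} Let $1=G_0<\dots<G_n=G$ be a chief series, and let $E_i$ be the image of $E\cap\V(\Z G,G_i)$ in $\V(\Z[G/G_{i-1}])$. By Lemma~\ref{LemDetected}(a) some $E_i$ is not detected in $G/G_{i-1}$. Then $E_i$ has rank at least two, and by Lemma~\ref{LemDetected}(b) the factor $N=G_i/G_{i-1}$, which has even order, is not abelian.

We claim that $N$ is not isomorphic to $A_7$ or to $\PSL_2(q)$ with $q$ odd. Otherwise $H^2(N)$ has a unique non-zero element $w$. In the corresponding double cover all involutions of $N$ lift to elements of order $4$, so $w$ has value $1$ at every involution. By Lemma~\ref{LemRelative} the quadratic form $\rho_N^*w$ has value $1$ at all non-trivial elements of $E_i$. So $E_i$ has rank two by Lemma~\ref{LemPolynomial}(a), and
\[\rho_N^*w=y_1^2+y_1y_2+y_2^2,\qquad\rho_N^*(Sq^1w)=Sq^1(\rho_N^*w)=y_1y_2(y_1+y_2).\]
These polynomials have no common zero over $\overline\F_2$ except $0$. By Lemma~\ref{LemRelative}(a) the group $E_i$ is detected, and this proves the claim.

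Assume that $R=O_2(G)\neq1$. All abelian normal subgroups of $G$ are cyclic. By a theorem of P.~Hall \cite[III.13.10]{Huppert} the group $R$ is therefore a central product of a trivial or extraspecial group with a cyclic, dihedral, semidihedral or quaternion group. As its rank is at most two, $\Out(R)$ is solvable, unless $R\cong D_8\circ Q_8$ and $\Out(R)\cong S_5$. A component $L$ of $G$ is not simple, since otherwise $L\times R$ would have rank at least three. The quasisimple groups of $2$-rank at most two whose centre is a non-trivial $2$-group are $2.A_7$, $\SL_2(q)$ and $\Sp_4(q)$ with $q$ odd. Two different components would have the same centre and their product would contain $Q_8\circ Q_8$, which has rank three. So $G$ has at most one component $L$, and we put $L=1$ if there is none. The group $G/RL$ embeds in $\Out(R)\times\Out(L)$, and $\Out(L)$ is solvable.

Choose the chief series through $Z(L)$ and $L$. Since $A_5\cong\PSL_2(5)$, the claim leaves only $L\cong\Sp_4(q)$ and $N=L/Z(L)$. Every non-trivial element of $E_i$ is then rationally conjugate to the image of a non-central involution of $L$. Such an involution has eigenvalues $1,1,-1,-1$ on the natural module. So it has Brauer character value $-3$ on the five-dimensional constituent of the exterior square. Inducing this character to $G/Z(L)$ and applying \eqref{EqPositive} to a subgroup of order $4$ of $E_i$ gives $5-9\geq0$, a contradiction.

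So $O_2(G)=1$ and $G$ is almost simple, with socle $L$ of $2$-rank two and $G/L$ solvable. By \cite{ABG} and the claim, $L$ is $M_{11}$, $\PSU_3(4)$ or $\PSL_3^\epsilon(q)$ with $q$ odd. Each of these has a single class of involutions. An involution in $\Aut(L)\setminus L$ is a field, graph or graph-field automorphism and centralizes a four-subgroup of $L$. So all involutions of $G$ lie in $L$. The groups $M_{11}$ and $\PSU_3(4)$ have ordinary characters of degree $10$ and $12$ with value $-2$ and $-4$ at involutions \cite{ATLAS}. For $\PSL_3^\epsilon(q)$ the third symmetric power of the natural module gives a Brauer character of degree $10$ with value $-2$. Inducing to $G$ and applying \eqref{EqPositive} to $E$ gives $10-14\geq0$ or $12-28\geq0$. This last contradiction proves the theorem. \hfill\qed

\begin{remark}
Suppose that $P$ is non-abelian of order $p^3$ and exponent $p$. A finite $p$-subgroup of $\V(\Z G)$ then has order at most $p^3$ and exponent at most $p$, so by Theorem~\ref{ThMain} it embeds in $G$. This applies to $\PSL_3(3)$, the group considered in \cite{KM}. It also applies to $Ru$ and $J_4$ for $p=3$ and to $Th$ for $p=5$. In these three groups all elements of order $p$ are conjugate. The multiplicities in \eqref{EqPositive} for $E\cong C_p^3$ are then multiplicities of linear characters in $\chi|_P$, hence non-negative integers. So Case 2 cannot be replaced by such a character argument.
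\end{remark}

\begin{remark}
Theorem~\ref{ThSteenrod} and the results of Section 2 hold in any rank. What ties our proof to rank three is the list of Sylow subgroups. The class used in Case 2 comes from a faithful representation of degree $p$, and a $p$-group of rank three need not have one. We do not know how to exclude $C_p^4$ when $P$ is, for example, an arbitrary group of rank three and exponent $p$.
\end{remark}

\begin{thebibliography}{MRSW87}

\bibitem[ABG73]{ABG}
J.~L. Alperin, R.~Brauer, and D.~Gorenstein, \emph{Finite simple groups of $2$-rank two}, Scripta Math. \textbf{29} (1973), 191--214.

\bibitem[AR05]{AR}
V.~Angeltveit and J.~Rognes, \emph{Hopf algebra structure on topological Hochschild homology}, Algebr. Geom. Topol. \textbf{5} (2005), 1223--1290.

\bibitem[BM17]{BM}
A.~B\"achle and L.~Margolis, \emph{Rational conjugacy of torsion units in integral group rings of non-solvable groups}, Proc. Edinb. Math. Soc. (2) \textbf{60} (2017), 813--830.

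\bibitem[Ben91]{Benson}
D.~J. Benson, \emph{Representations and cohomology I, II}, Cambridge University Press, 1991.

\bibitem[Bla61]{Blackburn}
N.~Blackburn, \emph{Generalizations of certain elementary theorems on $p$-groups}, Proc. London Math. Soc. (3) \textbf{11} (1961), 1--22.

\bibitem[B\"ok85]{Bokstedt}
M.~B\"okstedt, \emph{The topological Hochschild homology of $\Z$ and $\Z/p$}, preprint, Bielefeld, 1985.

\bibitem[CM21]{CM}
M.~Caicedo and L.~Margolis, \emph{Orders of units in integral group rings and blocks of defect $1$}, J. Lond. Math. Soc. (2) \textbf{103} (2021), 1515--1546.

\bibitem[Car84]{Carlson}
J.~F. Carlson, \emph{The variety of an indecomposable module is connected}, Invent. Math. \textbf{77} (1984), 291--299.

\bibitem[CL65]{CL}
J.~A. Cohn and D.~Livingstone, \emph{On the structure of group algebras. I}, Canad. J. Math. \textbf{17} (1965), 583--593.

\bibitem[Con85]{ATLAS}
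J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker, and R.~A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

\bibitem[DRV07]{DRV}
A.~D\'iaz, A.~Ruiz, and A.~Viruel, \emph{All $p$-local finite groups of rank two for odd prime $p$}, Trans. Amer. Math. Soc. \textbf{359} (2007), 1725--1764.

\bibitem[EM18]{EM18}
F.~Eisele and L.~Margolis, \emph{A counterexample to the first Zassenhaus conjecture}, Adv. Math. \textbf{339} (2018), 599--641.

\bibitem[EM22]{EM22}
F.~Eisele and L.~Margolis, \emph{Units in blocks of defect $1$ and the Zassenhaus conjecture}, arXiv:2212.06634.

\bibitem[GLS98]{GLS}
D.~Gorenstein, R.~Lyons, and R.~Solomon, \emph{The classification of the finite simple groups. Number 3}, Amer. Math. Soc., 1998.

\bibitem[Gre74]{Green}
J.~A. Green, \emph{Walking around the Brauer tree}, J. Austral. Math. Soc. \textbf{17} (1974), 197--213.

\bibitem[Her01]{HertweckIso}
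M.~Hertweck, \emph{A counterexample to the isomorphism problem for integral group rings}, Ann. of Math. (2) \textbf{154} (2001), 115--138.

\bibitem[Her07]{HertweckBrauer}
M.~Hertweck, \emph{Partial augmentations and Brauer character values of torsion units in group rings}, arXiv:math/0612429v2.

\bibitem[Her08]{HertweckCpCp}
M.~Hertweck, \emph{Unit groups of integral finite group rings with no noncyclic abelian finite $p$-subgroups}, Comm. Algebra \textbf{36} (2008), 3224--3229; arXiv:0704.0412.

\bibitem[Hup67]{Huppert}
B.~Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem[Kim07]{Kimmerle}
W.~Kimmerle, \emph{Torsion units in integral group rings of finite insoluble groups}, in: Mini-Workshop Arithmetik von Gruppenringen, Oberwolfach Rep. \textbf{4} (2007).

\bibitem[KM16]{KM}
W.~Kimmerle and L.~Margolis, \emph{$p$-subgroups of units in $\Z G$}, arXiv:1605.09599.

\bibitem[MRSW87]{MRSW}
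Z.~Marciniak, J.~Ritter, S.~K. Sehgal, and A.~Weiss, \emph{Torsion units in integral group rings of some metabelian groups. II}, J. Number Theory \textbf{25} (1987), 340--352.

\bibitem[Mar17]{MargolisSIP}
L.~Margolis, \emph{Subgroup Isomorphism Problem for units of integral group rings}, J. Group Theory \textbf{20} (2017), 289--307; arXiv:1511.04550.

\bibitem[Mar19]{MargolisConway}
L.~Margolis, \emph{On the Prime Graph Question for integral group rings of Conway simple groups}, J. Symbolic Comput. \textbf{95} (2019), 162--176.

\bibitem[PRV]{PRV}
E.~Pacifici, \'A.~del R\'io, and M.~Vergani, \emph{The $N$-prime graph and the Subgroup Isomorphism Problem}. See also B.~Verbeken, \emph{The $N$-Prime Graph Question is equivalent to the Prime Graph Question}, arXiv:2607.29105.

\bibitem[PS18]{PS}
C.~Parker and J.~Semeraro, \emph{Fusion systems on maximal class $3$-groups of rank two revisited}, arXiv:1809.01957.

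\bibitem[Seh93]{Sehgal}
S.~K. Sehgal, \emph{Units in integral group rings}, Longman, 1993.

\bibitem[Wei88]{Weiss}
A.~Weiss, \emph{Rigidity of $p$-adic $p$-torsion}, Ann. of Math. (2) \textbf{127} (1988), 317--332.

\end{thebibliography}

\end{document}
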